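\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Discontinuous biholomorphisms and branched self-maps]{Discontinuous biholomorphisms and branched self-maps of pseudoconvex domains with differentiable boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha<(\sqrt5-1)/2$ we construct two biholomorphic bounded pseudoconvex domains in $\C^2$, with boundaries of class $C^{1,\alpha}$, such that no biholomorphism between them extends to a homeomorphism of the closures. One boundary may instead be taken of class $C^k$, with $k$ arbitrarily large, and the other of class $C^{1,1/k^2}$. We also obtain a domain with $C^{1,\alpha}$ boundary and an automorphism having no continuous extension.

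We then show that, for every $N\geq2$ and every $\alpha<1$, the unit ball of $\C^N$ is a $C^{1,\alpha}$ limit of pseudoconvex domains carrying branched proper holomorphic self-maps. These maps have a fixed point. By contrast, on any bounded pseudoconvex domain with $C^\infty$ boundary, a proper self-map with an orbit that does not tend to the boundary is an automorphism. No boundary regularity of the map is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the boundary behaviour of biholomorphic and proper holomorphic mappings of bounded domains in $\C^N$, $N\geq2$. Much is known about mappings between the boundaries themselves. For example, Lamel and Mir \cite{LM} proved that the local automorphisms of the boundary of a bounded real-analytic domain are parametrized by jets of finite order. Such results apply to a mapping of the domain only once it is known to extend to the boundary, and the boundary version of Cartan's uniqueness theorem in \cite[Corollary 1.4]{LM} has this among its hypotheses. Behind that hypothesis lies one of the oldest questions of the subject: does regularity of the boundaries alone force a biholomorphism to extend?

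In one variable it does. A conformal map between Jordan domains extends to a homeomorphism of the closures, and the extension is a diffeomorphism if the boundaries are of class $C^{1,\alpha}$. In several variables, extension is known for strongly pseudoconvex domains \cite{Fe}, for pseudoconvex domains of finite type \cite{BC,DF3}, for real-analytic domains in $\C^2$ \cite{DP1}, and in many other cases; see \cite{DP2,PSS}. Counterexamples have been scarce. Fridman \cite{Fr} found one with piecewise smooth boundaries. Barrett \cite{Ba1} found one with real-analytic boundaries, but in non-Stein surfaces. We know of no earlier biholomorphism between bounded domains of $\C^N$ with $C^1$ boundaries that fails to extend continuously.

Our main result provides such maps. For real $\kappa>1$ with integer part $k$, we write $C^\kappa$ for the H\"older class $C^{k,\kappa-k}$, which means $C^k$ when $\kappa=k$.

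\begin{thm}\label{t:main}
Let $\kappa,\kappa'>1$ satisfy
\begin{equation}\label{e:range}
\kappa(\kappa-1)\,\kappa'(\kappa'-1)<1.
\end{equation}
Then there are bounded pseudoconvex domains $\Omega,\Omega'\subset\C^2$, with boundaries of class $C^\kappa$ and $C^{\kappa'}$ respectively, and a biholomorphism $H\colon\Omega\to\Omega'$ such that neither $H$ nor $H^{-1}$ extends continuously to the boundary. Moreover, no biholomorphism from $\Omega$ onto $\Omega'$ extends to a homeomorphism of the closures.
\end{thm}

Condition \eqref{e:range} holds for $\kappa=\kappa'=1+\alpha$ whenever $0<\alpha<(\sqrt5-1)/2$. It also holds for $\kappa=k$ and $\kappa'=1+1/k^2$, for every integer $k\geq2$. Thus no finite smoothness of one boundary suffices if the other is only assumed to have a H\"older continuous normal. The phenomenon occurs for automorphisms as well.

\begin{thm}\label{t:aut}
Let $0<\alpha<(\sqrt5-1)/2$. There is a bounded pseudoconvex domain in $\C^2$ with $C^{1,\alpha}$ boundary which has an automorphism of order two with no continuous extension to the boundary.
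\end{thm}

A second classical question concerns proper self-maps. Alexander \cite{Al} proved that every proper holomorphic self-map of the ball of $\C^N$, $N\geq2$, is an automorphism, and the same has long been conjectured for all bounded domains with smooth boundary. Cases where it is known include real-analytic pseudoconvex domains \cite{BB}, real-analytic domains when the map is smooth up to the boundary \cite{HP}, and several classes of circular domains \cite{Op,Ja}. The standard counterexamples are polydiscs and, more generally, basins of homogeneous polynomial maps. Even the basins of Latt\`es maps, whose boundaries are spherical almost everywhere, have singular points \cite{BL}. We show that basins can be very regular, and that Alexander's theorem is not stable under $C^{1,\alpha}$ perturbations of the ball.

\begin{thm}\label{t:alex}
Let $N\geq2$, $0<\alpha<1$ and $\varepsilon>0$. There is a function $g$ on $\PP^{N-1}$ with $\|g\|_{C^{1,\alpha}}<\varepsilon$ such that
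\[
\Omega=\{0\}\cup\{z\in\C^N\setminus\{0\}:\ |z|<e^{-g([z])}\}
\]
is pseudoconvex and admits a non-injective proper holomorphic self-map. This map is polynomial and fixes the origin.
\end{thm}

The statement becomes false if $g$ is required to be of class $C^2$ (Remark \ref{r:sharp}). For smooth pseudoconvex boundaries, there is no counterexample with a fixed point at all.

\begin{thm}\label{t:rigid}
Let $\Omega\subset\C^N$, $N\geq2$, be a bounded pseudoconvex domain with $C^\infty$ boundary, and let $H\colon\Omega\to\Omega$ be a proper holomorphic map. If some orbit $(H^k(z_0))_{k\geq1}$ has a limit point in $\Omega$, then $H$ is an automorphism.
\end{thm}

No finite type condition is imposed here, and $H$ is not assumed to extend to the boundary.

These results do not settle the two questions in the $C^\infty$ category. Theorem \ref{t:main} does not reach the case where both boundaries are of class $C^2$, and we do not know whether the range \eqref{e:range} is optimal. Theorem \ref{t:rigid} says nothing about maps all of whose orbits tend to the boundary.

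\section{A more precise statement and the main tools}

Theorems \ref{t:main} and \ref{t:aut} will be deduced from the following result, in which the mapping is explicit.

\begin{thm}\label{t:precise}
Let $a>0$ and $p,q>1$. There are bounded pseudoconvex domains $\Omega,\Omega'\subset\C^*\times\C^*$ and a branch of $\log w$ on $\Omega$ such that
\[
H(z,w)=(z\,w^{-ia},\,w^a)
\]
maps $\Omega$ biholomorphically onto $\Omega'$, and such that the following hold.
\begin{enumerate}
\item[{\rm(i)}] The boundaries meet $\{w=0\}$ in the closed annuli
\[
A=\{e^{-\pi}\leq|z|\leq1\}\times\{0\},\qquad A'=\{1\leq|z|\leq e^{a\pi}\}\times\{0\}.
\]
Outside these annuli they are $C^\infty$ and strongly pseudoconvex.
\item[{\rm(ii)}] $\partial\Omega$ is of class $C^\mu$ whenever $1<\mu<\min(p,1+a/q)$, and $\partial\Omega'$ is of class $C^{\mu}$ whenever $1<\mu<\min(q,1+1/(ap))$.
\item[{\rm(iii)}] The cluster set of $H$ at each point of $A$ is $A'$. The cluster set of $H^{-1}$ at each point of $A'$ is $A$.
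\item[{\rm(iv)}] If $a\neq1$, no biholomorphism $\Omega\to\Omega'$ extends to a homeomorphism of the closures.
\item[{\rm(v)}] If $a=1$ and $p=q$, then $\Omega$ can be chosen so that $(z,w)\mapsto(w^i/z,w)$ is an automorphism of $\Omega$.
\end{enumerate}
\end{thm}

Let us describe the idea. Near $A$, the domain $\Omega$ resembles the worm domain of Diederich and Forn\ae ss \cite{DF1}. It is nearly a union of half-planes which turn as $|z|$ varies. Kiselman \cite{Ki} and Barrett \cite{Ba2} studied such a model in logarithmic coordinates, where it becomes a tube over a parallelogram. One pair of opposite sides of the parallelogram corresponds to the edges of the half-planes, and the other pair to the two ends of the annulus.

Our observation is that the roles of the two pairs can be exchanged. This gives a second embedding of the same surface in $\C^2$. Both images have corners. To remove them, one must open up the ends of both annuli at once, and opening the ends in one picture bends the half-planes in the other. Condition \eqref{e:range} measures how much of this bending the two boundaries can absorb.

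Theorem \ref{t:alex} rests on the following fact.

\begin{prop}\label{p:poly}
For every $N\geq2$ there is $c_N>0$ such that, for every $d\geq1$, some homogeneous polynomial map $P\colon\C^N\to\C^N$ of degree $d$ satisfies
\[
c_N|z|^d\leq|P(z)|\leq|z|^d,\qquad z\in\C^N.
\]
\end{prop}

For $N=2$ this is closely related to the rational functions of degree $d$ with spherical derivative $O(\sqrt d)$ constructed by Barrett and Eremenko \cite{BE}. The use of sums of peak sections comes from Donaldson \cite{Do}; we give a short proof based on the Lov\'asz local lemma. The link between the Lipschitz constant of an endomorphism and the regularity of its Green function is classical, see \cite{DS}.

The proof of Theorem \ref{t:rigid} uses the transformation law of the Levi determinant, as in \cite{BB}. The difficulty is that a pseudoconvex domain need not have a plurisubharmonic defining function, so the usual Hopf lemma is not uniform along the iterates. We prove that it is uniform in the mean. We write $\mathbb D$ for the unit disc and $\partial_n$ for the outer normal derivative on $\partial\mathbb D$.

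\begin{prop}\label{p:hopf}
Let $\Omega\subset\C^N$ be a bounded pseudoconvex domain with $C^\infty$ boundary and smooth defining function $\rho$, and let $K\subset\Omega$ be compact. There is a constant $C$ such that
\[
\int_0^{2\pi}\log\partial_n(\rho\circ\gamma)(e^{i\theta})\,d\theta\geq-C
\]
for every holomorphic $\gamma\colon\mathbb D\to\Omega$ which is smooth on $\overline{\mathbb D}$ and satisfies $\gamma(\partial\mathbb D)\subset\partial\Omega$ and $\gamma(0)\in K$.
\end{prop}

In \S\ref{s:model} we set up the surface and the model domain, and in \S\ref{s:proof} we prove Theorem \ref{t:precise}. Propositions \ref{p:poly} and \ref{p:hopf} are proved in \S\ref{s:poly} and \S\ref{s:hopf}, which are independent of the preceding sections. The theorems of the introduction are deduced in \S\ref{s:end}.

\section{A complex surface with two embeddings in $\C^2$}\label{s:model}

We fix $a>0$ and $p,q>1$ throughout \S\ref{s:model} and \S\ref{s:proof}.

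\subsection{The two embeddings}
Let $\sigma=x_1+is$ and $\tau=x_2+iu$ be coordinates on $\C^2$. Let $X$ be the quotient of
\[
\{(\sigma,\tau):\ -\pi/2<s<3\pi/2,\ -\pi/2<u<3\pi/2\}
\]
by the group generated by $(\sigma,\tau)\mapsto(\sigma-2\pi/a,\tau+2\pi)$. The functions $s$, $u$ and
\[
r=\exp(x_1+x_2/a)
\]
are well defined on $X$. The map $(r,s,u)$ makes $X$ a circle bundle over $(0,\infty)\times(-\pi/2,3\pi/2)^2$. Set
\begin{equation}\label{e:charts}
\iota=(z,w)=(e^{i\tau},\,e^{\sigma+\tau/a}),\qquad
\iota'=(z',w')=(e^{-ia\sigma},\,e^{a\sigma+\tau}).
\end{equation}
Both are well defined, locally biholomorphic maps $X\to\C^*\times\C^*$.

They are also injective. If two points have the same $z$, we may choose representatives with the same $\tau$. If they also have the same $w$, then their coordinates $\sigma$ differ by an element of $2\pi i\mathbb Z$. This element is zero, since $s$ ranges over an open interval of length $2\pi$. The same argument applies to $\iota'$, with $\sigma$ and $\tau$ exchanged.

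With the branch $\log w=\sigma+\tau/a$, we have
\begin{equation}\label{e:H}
\iota'\circ\iota^{-1}(z,w)=(zw^{-ia},w^a).
\end{equation}
We shall also use the following relations:
\begin{equation}\label{e:W}
\begin{aligned}
u&=-\log|z|, & W&:=we^{-iu/a}=re^{is},\\
s&=a^{-1}\log|z'|,\qquad & W'&:=w'e^{-ias}=r^ae^{iu}.
\end{aligned}
\end{equation}
Thus $(z,W)$ and $(z',W')$ are smooth, non-holomorphic coordinate systems on $\C^*\times\C$.

\subsection{The profile}

\begin{lem}\label{l:G}
There is a smooth bijection $G\colon\R\to\R$ with $G'<0$ and $G''>0$ such that
\[
G(U)=-U^{1/q}\quad(U\geq1),\qquad G(U)=(-U)^p\quad(U\leq-1).
\]
If $p=q$, one can arrange that $G^{-1}=G$.
\end{lem}

\begin{proof}
The two prescribed pieces have positive second derivative. They end at $(-1,1)$ and $(1,-1)$, with slopes $-p$ and $-1/q$. The slope $-1$ of the chord joining these points lies strictly between $-p$ and $-1/q$. Hence the pieces can be joined smoothly with $G''>0$. Since $G'$ increases to $0$, it is negative.

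Suppose that $p=q$. On the curve $S=G(U)$, write $S+U$ as a function of $U-S$. This function has positive second derivative and slope in $(-1,1)$, and it is even outside $[-2,2]$. Replacing it by its even part gives a curve with the same properties which is symmetric in $S$ and $U$.
\end{proof}

The inverse $G^{-1}$ has the properties of Lemma \ref{l:G}, with $p$ and $q$ exchanged.

\subsection{The model domain}
Define $b=(ap+1)/(pq-1)$ and $c=(a+q)/(pq-1)$. These are the positive solutions of
\begin{equation}\label{e:bc}
qb=a+c,\qquad pc=1+b.
\end{equation}
On $X$ we set
\[
S=r^{-b}\sin s,\qquad U=r^{-c}\sin u,
\]
and we consider
\[
D_0=\{S>G(U)\}=\{U>G^{-1}(S)\}\subset X.
\]

\begin{rem}[Symmetry]\label{r:sym}
The definition of $D_0$ and the relations \eqref{e:bc} are preserved by the substitution
\[
(\sigma,\tau,r,a,p,q,b,c,G)\longmapsto(\tau,\sigma,r^a,1/a,q,p,c/a,b/a,G^{-1}),
\]
which exchanges $W$ and $W'$. Each computation below therefore needs to be done for only one of the two embeddings.
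\end{rem}

Let $r\leq1$. Since $G$ is decreasing, \eqref{e:bc} gives $r^bG(U)\geq r^bG(r^{-c})=-r^{a/q}$. Together with the symmetric inequality, this shows that
\begin{equation}\label{e:thin}
\sin s\geq-r^{a/q},\qquad \sin u\geq-r^{1/p}\qquad\text{on }\overline{D_0}\cap\{r\leq1\}.
\end{equation}
In particular, $s$ and $u$ lie in $[-\pi/4,5\pi/4]$ at the points of $\overline{D_0}$ where $r$ is small.

As a defining function of $D_0$ we take
\[
F=\big(r^bG(U)-\sin s\big)+\big(r^cG^{-1}(S)-\sin u\big).
\]
The two brackets always have the same sign, so $D_0=\{F<0\}$. Let
\[
E=(s-\pi/2)\,\partial_s+(u-\pi/2)\,\partial_u,\qquad \Gamma=\{s=u=\pi/2\}.
\]
At fixed $r$, the function $F$ has negative derivatives with respect to $\sin s$ and $\sin u$. Hence
\begin{equation}\label{e:E}
EF>0\ \text{ on }X\setminus\Gamma,\qquad F\leq-2\ \text{ on }\Gamma\cap\{r\leq1\}.
\end{equation}
Thus $\partial D_0\cap\{r<1\}$ is a smooth hypersurface of $X$.

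\section{Proof of Theorem \ref{t:precise}}\label{s:proof}

\subsection{Pseudoconvexity of the model}

\begin{lem}\label{l:psc}
There is $r_1\in(0,1)$ such that $D_0$ is strongly pseudoconvex at every boundary point with $r\leq r_1$.
\end{lem}

\begin{proof}
We distinguish three kinds of boundary points.

\emph{Points with $U>1$.} Near such a point $G(U)=-U^{1/q}$, and $y:=-\sin s$ is positive. By \eqref{e:bc}, the domain is given there by $r^a\sin u>y^q$. Since $r^a\sin u=e^{ax_1}\imag e^\tau$, this reads
\[
\imag e^\tau>\psi(\sigma),\qquad \psi=e^{-ax_1}y^q.
\]
The pair $(\sigma,e^\tau)$ is a local holomorphic coordinate system, so we need only check that $\Delta\psi>0$. We have
\[
\Delta\psi=e^{-ax_1}y^{q-2}\big(q(q-1)(1-y^2)+(a^2-q)y^2\big).
\]
By \eqref{e:thin}, $0<y\leq r^{a/q}$ at the boundary point. As $q>1$, the right hand side is positive for small $r$.

\emph{Points with $U<-1$.} Here $S>1$, and the preceding case applies by Remark \ref{r:sym}.

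\emph{Points with $|U|\leq1$.} Here $|S|\leq1$ as well. Consider a sequence of such points $(\sigma_j,\tau_j)$, at which $r$ takes values $\varepsilon_j\to0$. Passing to a subsequence, we may assume that the values of $S$ and $U$ converge to $S_*$ and $U_*$. We may also assume that the values of $\cos s$ and $\cos u$ converge to $e_1,e_2\in\{-1,1\}$. Introduce holomorphic coordinates by
\[
\sigma=\sigma_j+\varepsilon_j^b\,\hat\sigma,\qquad \tau=\tau_j+\varepsilon_j^c\,\hat\tau.
\]
In these coordinates
\[
r/\varepsilon_j\to1,\qquad S\to S_*+e_1\imag\hat\sigma,\qquad U\to U_*+e_2\imag\hat\tau,
\]
locally uniformly with all derivatives. The defining function $G(U)-S$ therefore converges in $C^2$ to
\[
G(U_*+e_2\imag\hat\tau)-S_*-e_1\imag\hat\sigma.
\]
The limit defines a strongly pseudoconvex domain, because $G''>0$. So $D_0$ is strongly pseudoconvex at $(\sigma_j,\tau_j)$ for large $j$. Since the sequence was arbitrary, the lemma follows.
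\end{proof}

We decrease $r_1$ so that $s,u\in[-\pi/4,5\pi/4]$ on $\overline{D_0}\cap\{r\leq r_1\}$.

\subsection{Closing up the domain}
The function
\[
h=\log(r/r_1)+(s-\pi/2)^2+(u-\pi/2)^2+1
\]
is strictly plurisubharmonic on $X$, since $\log r$ is pluriharmonic. It satisfies $Eh>0$ outside $\Gamma$, and $r<r_1$ wherever $h\leq0$. The set $B=\partial D_0\cap\{-1\leq h\leq0\}$ is compact. By Lemma \ref{l:psc}, we can choose $\Lambda\geq1$ so that $\tilde F=e^{\Lambda F}-1$ is strictly plurisubharmonic near $B$. Then we choose $0<\eta<1/8$ so small that $\tilde F$ is strictly plurisubharmonic near the compact set
\[
B_\eta=\{-2\eta\leq\tilde F\leq0,\ -2\eta\leq h\leq0\}.
\]

Let $\chi$ be a smooth, even, convex function on $\R$ with $\chi(t)=|t|$ for $|t|\geq\eta$. Define
\[
m=\tfrac12\big(\tilde F+h+\chi(\tilde F-h)\big),\qquad D=\{m<0\}\subset X.
\]
We have $\max(\tilde F,h)\leq m\leq\max(\tilde F,h)+\eta$, with equality on the left where $|\tilde F-h|\geq\eta$. Moreover $dm$ is a convex combination of $d\tilde F$ and $dh$, and the complex Hessian of $m$ is at least the same combination of their complex Hessians. This has the following consequences.

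First, $D\subset D_0\cap\{r<r_1\}$, and $D$ coincides with $D_0$ where $h<-2\eta$. Hence there is $r_2>0$ with
\begin{equation}\label{e:same}
D\cap\{r<r_2\}=D_0\cap\{r<r_2\}.
\end{equation}

Next, $Em>0$ outside $\Gamma$. On $\Gamma\cap\{r\leq1\}$ we have $\tilde F<-1/2$ by \eqref{e:E}. So $D\cap\Gamma=\Gamma\cap\{h<0\}$, which is connected, and $m=h$ near the zeros of $m$ on $\Gamma$. It follows that $dm\neq0$ on $\{m=0\}$. It also follows that $D$ is connected, since each of its points can be joined to $\Gamma$ within $D$ by following $-E$.

Finally, $D$ is strongly pseudoconvex at each point of its boundary in $X$. Indeed, if $\tilde F>h+\eta$ at such a point, then $m=\tilde F$ nearby and Lemma \ref{l:psc} applies. If $h>\tilde F+\eta$, then $m=h$ nearby. In the remaining case the point lies in $B_\eta$, and $m$ is strictly plurisubharmonic there.

We now set
\[
\Omega=\iota(D),\qquad\Omega'=\iota'(D).
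\]
These are bounded domains, and by \eqref{e:H} the map $H$ is a biholomorphism between them. For every $t>0$ the set $\overline D\cap\{r\geq t\}$ is compact in $X$. Hence $\partial\Omega\setminus\{w=0\}$ is the image under $\iota$ of the boundary of $D$ in $X$, so it is smooth and strongly pseudoconvex. In particular, $\Omega$ is a locally Stein open subset of the Stein manifold $\C\times\C^*$. Such a set is Stein \cite{DG}, so $\Omega$ is pseudoconvex. The same holds for $\Omega'$.

\subsection{Regularity along the annuli}
For $(W,v)\in\C\times\R$, define
\[
\Phi(W,v)=|W|^{1+b}\,G\big(v/|W|^c\big)\quad(W\neq0),\qquad\Phi(0,v)=\max(-v,0)^p.
\]

\begin{lem}\label{l:Phi}
If $1<\mu<\min(p,1+a/q)$, then $\Phi$ is locally of class $C^\mu$. Its first derivatives with respect to $W$ and $\overline W$ vanish on $\{W=0\}$.
\end{lem}

\begin{proof}
The function $\Phi$ is smooth where $W\neq0$. By \eqref{e:bc},
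\[
\Phi=(-v)^p\ \text{ if }v\leq-|W|^c,\qquad
\Phi=-|W|^{1+a/q}v^{1/q}\ \text{ if }v\geq|W|^c.
\]
Hence $\Phi$ is of class $C^\mu$ outside the origin, and its derivatives in $W$ and $\overline W$ vanish at $(0,v)$ for $v\neq0$.

To treat the origin, let $T(W,v)=(2W,2^cv)$. Then $\Phi\circ T=2^{1+b}\Phi$. Take $\theta\in C_c^\infty(\C\times\R)$ equal to $1$ near the origin, and put $\Psi=(\theta-\theta\circ T)\Phi$. This function has compact support not containing the origin, so it belongs to $C^\mu$. By telescoping,
\[
\theta\Phi=\sum_{j\geq0}2^{-j(1+b)}\,\Psi\circ T^j.
\]
The $C^\mu$ norm of the $j$-th term is $O\big(2^{-j(1+b)+j\mu\max(1,c)}\big)$. By \eqref{e:bc}, we have $\mu<1+a/q<1+b$ and $\mu c<pc=1+b$. So the series converges in $C^\mu$. The last assertion at $v=0$ follows by continuity.
\end{proof}

Multiply the inequality $\sin s>r^bG(U)$ by $r$. Using \eqref{e:W} and \eqref{e:same}, we obtain
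\begin{equation}\label{e:local}
\Omega\cap\{|w|<r_2\}=\big\{|w|<r_2,\ -\pi/2<u<3\pi/2,\ \Phi(W,\sin u)-\imag W<0\big\},
\end{equation}
where $u=-\log|z|$. Here we use that the right hand side contains no point with $W$ on the closed negative imaginary axis. This holds because $\Phi(W,\sin u)\geq-|W|^{1+a/q}$ for $|W|<1$.

Recall that $u\in[-\pi/4,5\pi/4]$ on $\overline\Omega$. On $\{w=0\}$, the function $\Phi(W,\sin u)-\imag W$ is nonnegative, and it vanishes exactly for $0\leq u\leq\pi$, that is, on $A$. By Lemma \ref{l:Phi}, it is of class $C^\mu$, and its derivative with respect to $\imag W$ equals $-1$ on $A$. It is therefore a $C^\mu$ defining function for $\Omega$ near $A$, and $\partial\Omega\cap\{w=0\}=A$.

By Remark \ref{r:sym}, the same argument applies to $\Omega'$ near $A'=\{w'=0,\ 0\leq s\leq\pi\}$, with $(a,p,q)$ replaced by $(1/a,q,p)$. This proves (i) and (ii).

\subsection{Completion of the proof}
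Let $(z_0,0)\in A$, put $u_0=-\log|z_0|$, and fix $s\in(0,\pi)$. Since $\sin u_0\geq0$, we have $r^bG(r^{-c}\sin u_0)\leq r^bG(0)<\sin s$ for small $r$. Hence the points $(z_0,re^{i(s+u_0/a)})$ lie in $\Omega$ for small $r$, and they tend to $(z_0,0)$ as $r\to0$. Their images under $H$ have coordinates
\[
z'=\frac{z_0}{|z_0|}\,e^{as}\,e^{-ia\log r},\qquad |w'|=r^a.
\]
These images accumulate on the whole circle $\{|z'|=e^{as},\ w'=0\}$. As $s$ is arbitrary and cluster sets are closed, the cluster set of $H$ at $(z_0,0)$ contains $A'$. It is contained in $\overline{\Omega'}\cap\{w'=0\}=A'$. The argument for $H^{-1}$ is the same, and (iii) follows.

To prove (iv), let $f\colon\overline\Omega\to\overline{\Omega'}$ be a homeomorphism which is biholomorphic from $\Omega$ onto $\Omega'$. Denote by $A^\circ$ and $A'^\circ$ the open annuli. Let $(z_0,0)\in A^\circ$. For $z$ near $z_0$ and small $t>0$, the points $(z,ite^{iu_0/a})$ belong to $\Omega$. Letting $t\to0$, we see that $f|_{A^\circ}$ is locally a uniform limit of holomorphic maps, and so is holomorphic. It is injective, with values in $\partial\Omega'$.

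A strongly pseudoconvex hypersurface contains no nonconstant holomorphic disc. Hence $f(A^\circ)\subset A'$, and $f(A^\circ)\subset A'^\circ$ by the open mapping theorem. The same reasoning applies to $f^{-1}$. The two annuli are thus conformally equivalent. Their ratios of radii are $e^\pi$ and $e^{a\pi}$, so $a=1$.

Finally, suppose that $a=1$ and $p=q$, and choose $G=G^{-1}$. Then $b=c$. The involution $(\sigma,\tau)\mapsto(\tau,\sigma)$ descends to $X$ and preserves $F$ and $h$. It therefore preserves $D$. In the coordinates $(z,w)$ it is given by $(z,w)\mapsto(e^{i\sigma},w)=(w^i/z,w)$. This proves (v), and Theorem \ref{t:precise} is established. \qed

\section{Homogeneous maps of almost constant modulus}\label{s:poly}

In this section $n=N-1$, and $C$ denotes constants depending only on $N$. For unit vectors $z,\xi\in\C^N$, put
\[
\varrho(z,\xi)=\sqrt d\,\arccos|\langle z,\xi\rangle|.
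\]
This is $\sqrt d$ times the Fubini--Study distance on $\PP^n$. We first record a consequence of Cauchy's estimates. Let $Q$ be a homogeneous polynomial map of degree $d$ with $|Q|\leq1$ on the unit sphere, and let $|z|=1$. Then
\begin{equation}\label{e:cauchy}
|Q(z+\zeta)|\leq(1+|\zeta|^2)^{d/2}\leq e^{1/2}\qquad\text{for }\zeta\perp z,\ |\zeta|\leq d^{-1/2}.
\end{equation}
Hence the first and second derivatives of $\zeta\mapsto Q(z+\zeta)$ at $0$ are bounded by $C\sqrt d$ and $Cd$. In particular, the function induced on $\PP^n$ by the restriction of $|Q|$ to the unit sphere is $C$-Lipschitz for $\varrho$.

We use the symmetric form of the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}. Suppose that each of finitely many events has probability at most $\pi_0$ and is mutually independent of all the others except at most $\nu$ of them. If $e\pi_0(\nu+1)\leq1$, then with positive probability none of the events occurs.

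\begin{proof}[Proof of Proposition \ref{p:poly}]
Choose unit vectors $\xi_1,\dots,\xi_M$ whose classes form a maximal $1$-separated subset of $(\PP^n,\varrho)$. The closed balls $B_i$ of radius $1$ about these points cover $\PP^n$. By comparing volumes, a ball of radius $R\geq1$ contains at most $CR^{2n}$ of the points. Similarly, for $0<\varepsilon<1$, each $B_i$ contains an $\varepsilon$-net with at most $C\varepsilon^{-2n}$ elements.

From $1-t^2/2\leq\cos t\leq e^{-t^2/2}$ on $[0,\pi/2]$, we get
\[
|\langle z,\xi\rangle|^d\leq e^{-\varrho(z,\xi)^2/2},\qquad
|\langle z,\xi\rangle|^d\geq\tfrac12\ \text{ if }\varrho(z,\xi)\leq1.
\]
Consequently there is a constant $C_0=C_0(N)\geq1$ such that, for $|z|=1$,
\begin{equation}\label{e:tail}
\sum_j|\langle z,\xi_j\rangle|^d\leq C_0,\qquad
\sum_{\varrho(z,\xi_j)>R}|\langle z,\xi_j\rangle|^d\leq C_0e^{-R^2/4}.
\end{equation}

Let $\varepsilon>0$ be small, and define $R$ by $C_0e^{-R^2/4}=\varepsilon$. Let $v_1,\dots,v_M$ be independent random vectors, uniformly distributed in the unit ball of $\C^N$. Set
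\[
P(z)=\sum_jv_j\langle z,\xi_j\rangle^d,\qquad
P_i(z)=\sum_{\varrho(\xi_i,\xi_j)\leq R+1}v_j\langle z,\xi_j\rangle^d.
\]
Let $\mathcal E_i$ be the event that $|P_i(z)|\leq2\varepsilon$ for some unit vector $z$ with $[z]\in B_i$.

By \eqref{e:tail} and \eqref{e:cauchy}, $|P_i|$ is $C$-Lipschitz. So $\mathcal E_i$ implies that $|P_i|\leq C\varepsilon$ at some point of the $\varepsilon$-net of $B_i$. At a given point of $B_i$, the coefficient of $v_i$ in $P_i$ has modulus at least $1/2$. Conditioning on the other $v_j$, we see that $|P_i|\leq C\varepsilon$ holds at that point with probability at most $(2C\varepsilon)^{2N}$. Therefore
\[
\operatorname{Prob}(\mathcal E_i)\leq C\varepsilon^{2N-2n}=C\varepsilon^2.
\]

The event $\mathcal E_i$ is mutually independent of the $\mathcal E_l$ with $\varrho(\xi_i,\xi_l)>2R+2$. This leaves at most $CR^{2n}\leq C(\log(C_0/\varepsilon))^n$ exceptions. The local lemma thus applies for some $\varepsilon>0$ depending only on $N$, and we can choose the $v_j$ so that no $\mathcal E_i$ occurs.

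If $|z|=1$ and $[z]\in B_i$, every index $j$ omitted from $P_i$ satisfies $\varrho(z,\xi_j)>R$. By \eqref{e:tail}, we obtain $\varepsilon\leq|P(z)|\leq C_0$. The map $P/C_0$ has the required property.
\end{proof}

\section{A Hopf lemma in the mean}\label{s:hopf}

Let $\Omega$ and $\rho$ be as in Proposition \ref{p:hopf}, and let $\mathcal L$ denote the complex Hessian of $\rho$. By a theorem of Diederich and Forn\ae ss \cite{DF2}, there are $\eta\in(0,1)$ and a plurisubharmonic function $\varphi$ on $\Omega$, continuous on $\overline\Omega$, such that
\begin{equation}\label{e:DF}
C^{-1}|\rho|^\eta\leq-\varphi\leq C|\rho|^\eta.
\end{equation}

\begin{lem}\label{l:levi}
There are a smooth $(1,0)$-form $\omega$ on $\overline\Omega$ and a constant $C$ such that, on $\overline\Omega$,
\[
\mathcal L(Z,Z)\geq2\real\big(\omega(Z)\,\overline{\partial\rho(Z)}\big)-C|\rho|\,|Z|^2,\qquad Z\in\C^N.
\]
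\end{lem}

\begin{proof}
Near $\partial\Omega$, choose a smooth $(1,0)$ vector field $\nu$ with $\partial\rho(\nu)=1$, and put $Z_0=Z-\partial\rho(Z)\nu$. The Hermitian form $Z\mapsto\mathcal L(Z_0,Z_0)$ has smooth coefficients and is nonnegative on $\partial\Omega$. It is therefore at least $-C|\rho||Z|^2$. Furthermore,
\[
\mathcal L(Z,Z)=\mathcal L(Z_0,Z_0)+2\real\big(\omega(Z)\overline{\partial\rho(Z)}\big),
\]
where $\omega(Z)=\mathcal L(Z_0,\nu)+\frac12\mathcal L(\nu,\nu)\,\partial\rho(Z)$. Multiply $\omega$ by a cutoff function equal to $1$ near $\partial\Omega$. On the remaining compact subset of $\Omega$, the inequality holds after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:hopf}]
Below, constants depend only on $\Omega$, $\rho$ and $K$. Put $h=-\rho\circ\gamma$ and $h_0=1-|\zeta|^2$.

By Cauchy's estimates, $\gamma$ maps a fixed disc about $0$ into a fixed compact subset of $\Omega$. Comparing the positive superharmonic function $-\varphi\circ\gamma$ with $\log(1/|\zeta|)$ and using \eqref{e:DF}, we find $h^\eta\geq C^{-1}h_0$. In particular,
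\begin{equation}\label{e:logh}
\int_{\mathbb D}\log h\geq-C.
\end{equation}
Green's formula gives
\begin{equation}\label{e:energy}
4\int_{\mathbb D}h_0|\gamma'|^2=\int_{\mathbb D}h_0\,\Delta|\gamma|^2\leq2\int_{\partial\mathbb D}|\gamma|^2\leq C.
\end{equation}

Let $\beta=\omega(\gamma')$, and consider the real vector field $V=4(\real\beta,-\imag\beta)$. Lemma \ref{l:levi} with $Z=\gamma'$ yields
\begin{equation}\label{e:drift}
\Delta h\leq V\cdot\nabla h+C|\gamma'|^2h.
\end{equation}
We have $|V|\leq C|\gamma'|$. Since $\gamma'$ is holomorphic, we also have
\begin{equation}\label{e:div}
|\operatorname{div}V|=8\,|\real\partial_{\bar\zeta}\beta|\leq C|\gamma'|^2.
\end{equation}

For fixed $\gamma$, the coefficients of \eqref{e:drift} are bounded. As $h>0$ in $\mathbb D$ and $h=0$ on $\partial\mathbb D$, the classical Hopf lemma gives $\partial_nh<0$. Hence $Y=\log(h/h_0)$ is smooth on $\overline{\mathbb D}$, and $2e^Y=\partial_n(\rho\circ\gamma)$ on $\partial\mathbb D$. Substituting $h=h_0e^Y$ in \eqref{e:drift} gives
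\[
h_0\Delta Y+2\nabla h_0\cdot\nabla Y+h_0|\nabla Y|^2-4\leq V\cdot\nabla h_0+h_0V\cdot\nabla Y+Ch_0|\gamma'|^2.
\]
Since $V\cdot\nabla Y\leq|\nabla Y|^2+|V|^2/4$, it follows that
\[
h_0\Delta Y+2\nabla h_0\cdot\nabla Y\leq4+V\cdot\nabla h_0+Ch_0|\gamma'|^2.
\]

We integrate over $\mathbb D$. We have $\int V\cdot\nabla h_0=-\int h_0\operatorname{div}V$, so the integral of the right hand side is at most $C$, by \eqref{e:div} and \eqref{e:energy}. The integral of the left hand side equals
\[
\int_{\mathbb D}\nabla h_0\cdot\nabla Y=4\int_{\mathbb D}Y-2\int_{\partial\mathbb D}Y.
\]
As $Y\geq\log h$, the estimate \eqref{e:logh} now gives $\int_{\partial\mathbb D}Y\geq-C$.
\end{proof}

\section{Proofs of Theorems \ref{t:main}, \ref{t:aut}, \ref{t:alex} and \ref{t:rigid}}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{e:range}, there are $p>\kappa$ and $q>\kappa'$ with $pq(\kappa-1)(\kappa'-1)<1$. Choose $a\neq1$ such that
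\[
q(\kappa-1)<a<\frac1{p(\kappa'-1)}.
\]
Then $\kappa<\min(p,1+a/q)$ and $\kappa'<\min(q,1+1/(ap))$. The result follows from Theorem \ref{t:precise} (ii)--(iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:aut}]
We have $1+\alpha<1/\alpha$. Apply Theorem \ref{t:precise} with $a=1$ and $p=q\in(1+\alpha,1/\alpha)$. By (ii), $\partial\Omega$ is of class $C^{1,\alpha}$. The automorphism in (v) has order two. Its first component is the reciprocal of the first component of $H$, so by (iii) it has no limit at any point of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:alex}]
Let $P$ be given by Proposition \ref{p:poly}, with $d$ large, and let $f$ be the induced endomorphism of $\PP^{N-1}$. The function
\[
\phi([z])=\log|P(z)|-d\log|z|
\]
is smooth on $\PP^{N-1}$, and $|\phi|\leq\log(1/c_N)$.

We measure derivatives at a point $[z]$, $|z|=1$, in the chart $z^\perp\ni\zeta\mapsto[z+\zeta]$. By \eqref{e:cauchy} and the bound $|P(z)|\geq c_N$, the first and second derivatives of $\phi$ and of $f$ are $O(\sqrt d)$ and $O(d)$ respectively. By the chain rule, there is $C_1=C_1(N)\geq1$ such that
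\[
\|\phi\|_{C^2}\leq C_1d,\qquad\|v\circ f\|_{C^2}\leq C_1d\,\|v\|_{C^2}\quad\text{for all }v\in C^2(\PP^{N-1}).
\]
Hence $\|\phi\circ f^k\|_{C^2}\leq(C_1d)^{k+1}$. Interpolating with the uniform bound on $\phi$, we obtain
\[
\|\phi\circ f^k\|_{C^{1,\alpha}}\leq C(C_1d)^{(k+1)(1+\alpha)/2},
\]
where $C$ depends only on $N$ and $\alpha$. So $g=\sum_{k\geq0}d^{-k-1}\phi\circ f^k$ satisfies
\[
\|g\|_{C^{1,\alpha}}\leq C\sum_{k\geq0}\big(C_1d^{-(1-\alpha)/2}\big)^{k+1}.
\]
This is less than $\varepsilon$ if $d$ is large enough.

By induction on $k$,
\[
d^{-k}\log|P^k(z)|=\log|z|+\sum_{j<k}d^{-j-1}\phi\circ f^j([z]).
\]
Thus $\mathcal G(z)=\log|z|+g([z])$ is a uniform limit of plurisubharmonic functions, and $\mathcal G\circ P=d\,\mathcal G$. It follows that $\Omega=\{\mathcal G<0\}$ is pseudoconvex and that $P^{-1}(\Omega)=\Omega$. Since $P\colon\C^N\to\C^N$ is proper of topological degree $d^N>1$, so is $P\colon\Omega\to\Omega$.
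\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
We use a theorem of Bell \cite{Be}: a proper holomorphic map between bounded pseudoconvex domains in $\C^N$ with $C^\infty$ boundaries extends smoothly to the boundary near each strongly pseudoconvex boundary point of the source.

Choose a subsequence $H^{k_j}$ converging locally uniformly to a map $R$ with $R(z_0)\in\Omega$. Applying the maximum principle to $\varphi\circ R$, with $\varphi$ as in \eqref{e:DF}, we get $R(\Omega)\subset\Omega$. Let $J_k$ be the Jacobian determinant of $H^k$. We first show that the Jacobian determinant of $R$ is not identically zero.

Let $\xi$ be a point of $\partial\Omega$ farthest from the origin. The boundary is strongly convex near $\xi$. For small $t>0$, the cap
\[
\mathcal U=\{z\in\Omega:\ \real\langle z,\xi\rangle>|\xi|^2-t\}
\]
is convex, and $\Sigma=\overline{\mathcal U}\cap\partial\Omega$ consists of strongly pseudoconvex points. By Bell's theorem, every $H^k$ is smooth up to the boundary near $\Sigma$. We can therefore write $\rho\circ H^k=\lambda_k\rho$ there, with $\lambda_k$ smooth.

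Apply Lemma \ref{l:levi} to the vectors $Z=\partial H^k/\partial z_l$ and sum over $l$. This shows that $-\rho\circ H^k$ satisfies, near $\Sigma$, an inequality of the form \eqref{e:drift} with bounded coefficients. By the classical Hopf lemma, $\lambda_k>0$ on $\Sigma$.

Consider the Levi determinant
\[
L=-\det\begin{pmatrix}0&\rho_{\bar l}\\ \rho_j&\rho_{j\bar l}\end{pmatrix}
\]
on $\partial\Omega$. It is bounded, nonnegative, and positive on $\Sigma$. Computing this determinant for $\rho\circ H^k=\lambda_k\rho$ in two ways gives $|J_k|^2\,L\circ H^k=\lambda_k^{N+1}L$ on $\Sigma$. Hence there is $c_0>0$, independent of $k$, such that
\begin{equation}\label{e:J}
|J_k|^2\geq c_0\lambda_k^{N+1}>0\quad\text{on }\Sigma.
\end{equation}

It follows that $J_k$ has no zero in $\mathcal U$. Otherwise, by \eqref{e:J}, the function $\real\langle z,\xi\rangle$ would attain a maximum on the hypersurface $\mathcal U\cap\{J_k=0\}$. It would then be constant on an irreducible component. That component would be a compact analytic set of dimension $N-1\geq1$, which is impossible.

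Take a complex line which meets $\mathcal U$ and on which $\langle z,\xi\rangle$ is constant. It intersects $\mathcal U$ in a smoothly bounded convex planar domain whose boundary lies in $\Sigma$. Let $\gamma$ be a conformal map of $\mathbb D$ onto this domain; it is smooth on $\overline{\mathbb D}$. The discs $H^{k_j}\circ\gamma$ have their centres in a compact subset of $\Omega$, and
\[
\partial_n(\rho\circ H^{k_j}\circ\gamma)=(\lambda_{k_j}\circ\gamma)\,\partial_n(\rho\circ\gamma).
\]
By Proposition \ref{p:hopf}, the mean of $\log\lambda_{k_j}\circ\gamma$ over $\partial\mathbb D$ is bounded below, independently of $j$. The function $\log|J_{k_j}\circ\gamma|$ is harmonic, so \eqref{e:J} gives a positive lower bound for $|J_{k_j}(\gamma(0))|$. Thus the Jacobian determinant of $R$ does not vanish at $\gamma(0)$.

We conclude by an argument of H.~Cartan. Passing to a further subsequence, we may assume that $H^{k_{j+1}-k_j}$ converges locally uniformly to a map $I$. Then $I\circ R=R$. Since $R(\Omega)$ has interior points, $I$ is the identity. If $H(z)=H(z')$, it follows that $z=I(z)=I(z')=z'$. So $H$ is injective. Being proper, it is also surjective, and hence it is an automorphism.
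\end{proof}

\begin{rem}\label{r:sharp}
Let $\Omega$ be a pseudoconvex domain of the form in Theorem \ref{t:alex}, with $g$ of class $C^2$. Let $H$ be a polynomial map which fixes $0$ and is a proper self-map of $\Omega$. We claim that $H$ is an automorphism.

Take $\rho=\log|z|+g([z])$, which is plurisubharmonic. The Schwarz lemma gives $\rho\circ H^k\leq\rho$. Hence every limit $R$ of the iterates maps $\Omega$ into itself, and the ratio $\lambda_k$ of the normal derivatives of $\rho\circ H^k$ and $\rho$ is at least $1$. The transformation law of $L$ requires only two derivatives, so \eqref{e:J} gives $|J_k|^2\geq c_0$ on $\Sigma$. As before, $J_k$ has no zero in $\mathcal U$. The maximum principle for $1/J_k$ on the slices $\langle z,\xi\rangle=\mathrm{const}$ then gives $|J_k|^2\geq c_0$ on $\mathcal U$, and Cartan's argument applies. Thus $C^{1,\alpha}$ cannot be replaced by $C^2$ in Theorem \ref{t:alex}.
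\end{rem}

\end{document}
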